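\documentclass[reqno, 11pt]{amsart}
\usepackage{amsfonts, amsthm, amsmath, amssymb}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
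\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\md}[1]{\ (\mathrm{mod}\ #1)}

\title{Octahedral newforms and cyclic decomposition groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an asymptotic formula for the number of octahedral newforms of weight one with real character and square-free level at most $X$. The count has order $X\log X$ and its leading constant is a product of local masses. We obtain the same for even octahedral Galois representations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

Deligne--Serre~\cite{DS} attached to each newform of weight one a Galois representation whose projective image is dihedral, $A_4$, $S_4$ or $A_5$. Dihedral forms are counted by class groups of quadratic fields. The problem of counting the other three kinds goes back to Serre~\cite{Serre}, and the literature on it is concerned with upper bounds. In this paper we solve the problem on average for forms of type $S_4$, known as \textit{octahedral}, when the level is square-free and the character is real. We find that their mean number grows like the logarithm of the level.

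For a square-free integer $N\geq 1$ let $s(N)$ be the number of isomorphism classes of continuous representations $\rho:G_\Q\to \GL_2(\CC)$ that have Artin conductor $N$, projective image $S_4$ and $(\det\rho)^2=1$. We shall see that $s(N)=0$ for even $N$, and that $\rho$ is odd exactly when $N\equiv -1\md 4$. Put
$$\fS:=\prod_{p\ \mathrm{prime}}\left(1-\frac1p\right)^2\left(1+\frac2p\right)=0.2867\ldots,\qquad c_{-1}:=\frac{3}{32},\qquad c_{1}:=\frac{1}{96}.$$

\begin{theorem}\label{thm:main}
For each $\nu\in\{1,-1\}$ we have, as $X\to\infty$,
$$\sum_{\substack{N\leq X,\ N\ \mathrm{square\text{-}free}\\ N\equiv \nu \md 4}} s(N)=(c_\nu\fS+o(1))\,X\log X.$$
\end{theorem}

\begin{corollary}\label{cor:forms}
The number of normalised octahedral newforms of weight one with real character and square-free level at most $X$ is asymptotic to $\frac{3}{32}\fS X\log X$.
\end{corollary}

Thus the space $S_1(N,(\frac{-N}{\cdot}))$ contains on average $\frac{3\pi^2}{64}\fS\log N$ octahedral newforms, as $N$ runs over the square-free integers that are $3$ modulo $4$.

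Bounds for the number of octahedral forms by a fixed power of the level were proved by Duke~\cite{Duke}, Michel--Venkatesh~\cite{MV} and Kl\"uners~\cite{Kl}, and on average by Ellenberg~\cite{Ell}. The closest earlier result is due to Bhargava--Ghate~\cite{BG}, who used Bhargava's count of quartic fields~\cite{B05} to show that the average over prime levels is bounded. Corollary~\ref{cor:forms} shows that boundedness fails over square-free levels. To our knowledge it is the first asymptotic formula for non-dihedral forms of weight one ordered by level, other than for the twists of a fixed form. For two-dimensional representations with image $D_4$ an asymptotic was obtained by Altu\u{g}--Shankar--Varma--Wilson~\cite{ASVW}.

\begin{remark}[The leading constant]\label{rem:constant}
Fix $S_4\subset\PGL_2(\CC)$. Up to conjugacy, our representations take values in the group
$$\Gamma:=\{g\in \GL_2(\CC): g \textrm{ maps into } S_4,\ \det g=\pm1\},$$
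which has order $96$. By a \textit{reflection} we mean a matrix with eigenvalues $1$ and $-1$. There are $18$ reflections in $\Gamma$ and they form two conjugacy classes. One has
$$c_\nu\fS=\frac{m_\infty}{96}\prod_p\left(1-\frac1p\right)^2m_p,$$
where $m_2=1$, $m_p=1+2/p$ for odd $p$, and $m_\infty\in\{18,2\}$ is the number of permitted images of complex conjugation. This is the shape suggested by the heuristics of Malle~\cite{Malle} and Bhargava~\cite{B07}.
\end{remark}

\subsection{Cyclic decomposition groups}
A projective representation has a lift of square-free conductor only if it meets a condition at each ramified prime. This turns Theorem~\ref{thm:main} into a question on local solubility in a family of quartic fields. Inertia and decomposition groups always refer to the Galois closure, and number fields are taken up to isomorphism.

\begin{definition}\label{def:K}
Let $\mathcal K$ be the set of quartic $S_4$-fields that are unramified at $2$ and whose inertia groups have order at most $2$. For $K\in\mathcal K$ let $f(K)$ be the product of the primes whose inertia group is generated by a double transposition. We write
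$$\Disc(K)=d(K)f(K)^2\quad\textrm{ and }\quad N(K):=|d(K)|f(K),$$
so that $N(K)$ is the product of the ramified primes. For $p\mid N(K)$ let $\epsilon_p(K)=1$ if the decomposition group at $p$ is cyclic and $\epsilon_p(K)=-1$ otherwise. Let $\kappa(K)=1$ if $K$ is totally real and $\kappa(K)=-1$ otherwise. Lastly, put
$$w(K):=\prod_{p\mid N(K)}(1+\epsilon_p(K)).$$
\end{definition}

\begin{theorem}\label{thm:fields}
For each $\nu\in\{1,-1\}$ we have, as $X\to\infty$,
$$\sum_{\substack{K\in\mathcal K,\ N(K)\leq X\\ \kappa(K)=\nu}}w(K)=(c_\nu\fS+o(1))\,X\log X.$$
\end{theorem}

The geometry of numbers gives access to $\epsilon_p(K)$ only for primes below a small power of the discriminant. That falls well short of an asymptotic, since $w(K)$ depends on every ramified prime. It does give the following upper bound, which is proved in \S\ref{s:sieve}.

\begin{theorem}\label{thm:sieve}
There is an absolute constant $\eta_0>0$ such that for all $X\geq 2$ and $1\leq f\leq X^{\eta_0}$ we have
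$$\sum_{\substack{K\in\mathcal K,\ N(K)\leq X\\ f(K)=f}}w(K)\ll\frac{X}{\phi(f)},$$
with an absolute implied constant.
\end{theorem}

Hence the fields with $f(K)=X^{o(1)}$ can be discarded. For the others we fix the cubic resolvent $F$ and use $f(K)$ as a summation variable.

\subsection{Short character sums}
The resulting sums involve quadratic characters of $F$, and their length can be an arbitrarily small power of $\Disc(F)$. We obtain cancellation for almost all of them.

For an $S_3$-cubic or $S_4$-quartic field $L$, let $\std_L$ be the irreducible Artin representation with $\Ind_L^\Q 1=1\oplus\std_L$. Let $\chi_4$ be the non-principal character modulo $4$. We denote by $\mathcal S(Q)$ the set of isomorphism classes of three-dimensional representations
$$\xi\otimes\std_L\ \ (L\textrm{ quartic})\qquad\textrm{ and }\qquad \xi\otimes(1\oplus\std_L)\ \ (L\textrm{ cubic}),$$
where $\xi\in\{1,\chi_4\}$ and $L$ is as above with $|\Disc(L)|\leq Q$. For an Artin representation $\sigma$ write $L(s,\sigma)=\sum_n a_\sigma(n)n^{-s}$ and
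$$M_\sigma(y;q):=\sum_{\substack{n\leq y\\ \gcd(n,q)=1}}\mu(n)^2a_\sigma(n).$$

\begin{theorem}\label{thm:analytic}
\textnormal{(i)} For $\sigma\in\mathcal S(Q)$ and an integer $q\geq1$ there is $r_\sigma(q)\ll(\log 2qQ)^2$, which vanishes unless $\sigma$ contains the trivial representation, such that for all $y\geq1$ one has
$$M_\sigma(y;q)=r_\sigma(q)y+O\left(qQ^2y^{1-1/400}\right).$$
The implied constants are absolute.\\
\textnormal{(ii)} For each $\eta\in(0,1)$ there is $\delta>0$ with the following property. If $X\geq2$, then all but $O_\eta(X^\eta)$ elements $\sigma$ of $\mathcal S(X^4)$ satisfy
$$M_\sigma(y;q)=r_\sigma(q)y+O_\eta\left(yX^{-\delta}\right)\quad\textrm{ for all } y\geq X^\eta \textrm{ and all } q\leq X^2.$$
\end{theorem}

This is proved in \S\ref{s:sums}. It is an instance of Linnik's method, in the form given to it by Duke--Kowalski~\cite{DK}.

\subsection{The method}
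The quartic fields with resolvent $F$ correspond to certain quadratic characters $\chi$ of $F$, and the signs $\epsilon_p$ can be read from the values of $\chi$. We then proceed as follows.
\begin{enumerate}
\item \textbf{Reflect}: expand $w(K)$ as a sum over factorisations $f(K)=f_1f_2$ and divisors of $d(K)$. A reciprocity law for the $\epsilon_p$ lets us assume that $\chi$ is evaluated at the smaller factor $f_1$.
\item \textbf{Dualise}: sum over all $\chi$ of a given conductor. The class group of $F$ cancels from the main term and the summand becomes a Hecke character in the larger variable $f_2$.
\item \textbf{Average}: sum over $f_2$ by Theorem~\ref{thm:analytic}, and then over $F$.
\end{enumerate}
Expanding local conditions into characters and pairing complementary terms by reciprocity is familiar from the work of Friedlander--Iwaniec~\cite{FI} on conics. Quartic fields with a fixed resolvent, without the weight $w$, were counted by Cohen--Thorne~\cite{CT}. A division into ranges according to the size of a resolvent also appears in~\cite{ASVW} and in the work of Shankar--Thorne~\cite{ST} on cubic fields.

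\begin{remark}[Limits of the method]
The fields with $f(K)=1$ give the representations with image $\GL_2(\mathbb F_3)$, and these include all those of prime conductor in our family. Theorem~\ref{thm:sieve} bounds their number by $O(X)$, but we do not prove an asymptotic for them. Nor do we treat non-real characters or icosahedral forms.
\end{remark}

\section{The sieve}\label{s:sieve}

In this section we prove Theorem~\ref{thm:sieve}. Let $V$ be the space of pairs of ternary quadratic forms, acted on by $G=\{(g_2,g_3)\in\GL_2\times\GL_3:\det g_2\det g_3=1\}$. By Bhargava~\cite{B04}, the $G(\Z)$-orbits on $V(\Z)$ correspond to quartic rings together with a cubic resolvent ring. The correspondence preserves discriminants, identifies stabilisers with automorphism groups and holds equally over $\Z_p$. A maximal ring has exactly one resolvent. We call an orbit \textit{generic} if both rings are integral domains, so that each $K\in\mathcal K$ gives one generic orbit.

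We need the power-saving form of Bhargava's count~\cite{B05} in residue classes, due to Belabas--Bhargava--Pomerance~\cite[\S 4]{BBP}. The following weak version suffices.

\begin{lemma}\label{lem:BBP}
There are absolute constants $C_0,A,\vartheta>0$ with the following property. Let $\mathcal L\subset V(\Z)$ be a $G(\Z)$-invariant union of residue classes modulo $m$, of density $\mu(\mathcal L)$. Then for $Z\geq1$ the number of generic orbits in $\mathcal L$ with $|\Disc|\leq Z$ is $C_0\mu(\mathcal L)Z+O(m^AZ^{1-\vartheta})$.
\end{lemma}

Let $p$ be odd and consider an orbit whose quartic ring is maximal at $p$. We say that it has
\begin{itemize}
\item \textit{type} I at $p$ if inertia is generated by a transposition and the decomposition group is cyclic,
\item \textit{type} II at $p$ if inertia is generated by a transposition and the decomposition group is not cyclic,
\item \textit{type} III at $p$ if inertia is generated by a double transposition and the decomposition group is cyclic.
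\end{itemize}
Let $v_p=\#G(\mathbb F_p)p^{-12}=(1-p^{-1})(1-p^{-2})^2(1-p^{-3})$, and define multiplicative functions on the square-free integers by $g(p)=v_p/(2p)$ and $h(p)=v_p/(2p^2)$.

\begin{lemma}\label{lem:types}
There is an absolute constant $P_0\geq3$ with the following property. Let $a,b,e$ be pairwise coprime square-free integers with no prime factor $p\leq P_0$. The number of generic orbits with $|\Disc|\leq Z$ that have type \textnormal{I} at each $p\mid a$, type \textnormal{II} at each $p\mid b$ and type \textnormal{III} at each $p\mid e$ is
$$C_0\,g(a)g(b)h(e)Z+O\left((abe)^{5A}Z^{1-\vartheta}\right).$$
\end{lemma}

\begin{proof}
Both $G$ and $V$ have dimension $12$. The Jacobian of the orbit map at $x\in V$ is a non-zero relative invariant of degree $12$, hence a constant multiple of $\Disc(x)$. Take $P_0$ so that this constant is a unit at all $p>P_0$. Then the set of $x\in V(\Z_p)$ that give a fixed maximal ring $R$ is an orbit of measure $v_p|\Disc(R)|_p/\#\mathrm{Aut}(R)$. When $p^3\nmid\Disc(R)$, Hensel's lemma shows that this orbit is a union of residue classes modulo $p^5$.

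The sum of $1/\#\mathrm{Aut}(R)$ over the rings of a given type is $1/24$ times the number of homomorphisms $G_{\Q_p}\to S_4$ of that type. Such a homomorphism amounts to an involution $\tau$, generating inertia, together with an image of Frobenius in the centraliser of $\tau$. There are $6\cdot2$ choices for type I, $6\cdot 2$ for type II and $3\cdot4$ for type III. The three densities are therefore $g(p),g(p),h(p)$, and we apply Lemma~\ref{lem:BBP} with $m=(abe)^5$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sieve}}
We follow the method of Wolke~\cite{Wolke} and Shiu~\cite{Shiu}, and we may assume that $X$ is large. Put $z=X^{\eta_0}$ and $Z=Xf$. Let $\mathcal B$ be the set of $K\in\mathcal K$ with $f(K)=f$, $N(K)\leq X$ and $w(K)\neq0$. These fields satisfy $|\Disc(K)|\leq Z$. Let $e$ be the product of the primes $p>P_0$ that divide $f$, write $\omega(n)$ for the number of prime divisors of $n$, and set
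$$W:=\frac{Z}{2^{\omega(e)}e\phi(e)}.$$
Since $2^{\omega(f)}W\ll X/\phi(f)$, it suffices to prove that
\begin{equation}\label{eq:goal}
\sum_{K\in\mathcal B}2^{\omega(d(K))}\ll W.
\end{equation}

Let $2\leq y\leq z$, and let $a\leq z$ be square-free, coprime to $e$ and free of primes $p\leq P_0$. Denote by $\mathcal B(a,y)$ the set of $K\in\mathcal B$ such that $a\mid d(K)$ and $d(K)/a$ has no prime factor in $(P_0,y]$. Such a field has type I at all $p\mid a$ and type III at all $p\mid e$. It has neither type I nor type II at the primes $p\nmid ae$ in $(P_0,y]$. By Lemma~\ref{lem:types} and Selberg's upper bound sieve of level $y^2$ we get
$$\#\mathcal B(a,y)\ll Zg(a)h(e)\prod_{\substack{P_0<p\leq y\\ p\nmid ae}}(1-2g(p))+(aey^2)^{5A+4}Z^{1-\vartheta}.$$
We have $2g(p)\leq1/p$ and $2g(p)=1/p+O(1/p^2)$. As $a,e,y\leq X^{\eta_0}$, we can fix $\eta_0$ so small that this gives
\begin{equation}\label{eq:selberg}
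\#\mathcal B(a,y)\ll\frac{W}{2^{\omega(a)}\phi(a)\log y}.
\end{equation}

For $K\in\mathcal B$ list the prime factors $p>P_0$ of $d(K)$ in increasing order. Let $a$ be the longest initial product that is at most $z$, and let $\ell$ be the next prime in the list, with $\ell=\infty$ if there is none. Then $2^{\omega(d(K))}\ll 2^{\omega(a)}2^{\log X/\log\ell}$. If $\ell>\sqrt z$ then $K\in\mathcal B(a,\sqrt z)$, so by~\eqref{eq:selberg} these fields contribute
$$\ll\frac{W}{\log z}\sum_{a\leq z}\frac1{\phi(a)}\ll W$$
to~\eqref{eq:goal}. Otherwise $a>\sqrt z$, and $z^{1/(j+1)}<\ell\leq z^{1/j}$ for some integer $j\geq2$. In this case $K\in\mathcal B(a,z^{1/(j+1)})$, and $z^{1/(j+1)}\geq P_0^{2/3}\geq2$. The contribution of a given $j$ is therefore
\begin{equation}\label{eq:j}
\ll 2^{(j+1)/\eta_0}\frac{(j+1)W}{\log z}\sum_{\substack{a>\sqrt z\\ p\mid a\Rightarrow p\leq z^{1/j}}}\frac{\mu(a)^2}{\phi(a)}.
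\end{equation}
We use Rankin's trick with exponent $\lambda=4j/(\eta_0\log z)$. For $p\leq z^{1/j}$ one has $\lambda\log p\leq4/\eta_0$, hence $p^\lambda=1+O(\lambda\log p)$. The sum over $a$ is thus at most
$$z^{-\lambda/2}\prod_{p\leq z^{1/j}}\left(1+\frac{p^\lambda}{p-1}\right)\ll \exp(-2j/\eta_0)\log z.$$
Summing~\eqref{eq:j} over $j\geq2$ gives $O(W)$, which proves~\eqref{eq:goal}.\qed

\section{Character sums}\label{s:sums}

We prove Theorem~\ref{thm:analytic} in \S\S\ref{s:long}--\ref{s:short}. In \S\ref{s:mean} we compute the mean of the constants $r_\sigma(q)$ that will form the main term.

\subsection{Long sums}\label{s:long}
Recall that a representation is monomial if it is induced from a one-dimensional character. All irreducible representations of $S_3$ and $S_4$ are monomial. By Mackey's formula, a tensor product of monomial representations is a direct sum of monomial ones.

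\begin{lemma}\label{lem:long}
Let $\pi$ be a direct sum of monomial Artin representations of $G_\Q$, of total dimension at most $9$ and with no trivial constituent. Let $Q$ be a multiple of its conductor and let $P\geq9^{400}$. Let $b$ be a completely multiplicative function with $|b(p)|\leq9$ for all $p$, with $b(p)=0$ for $p\leq P$, and with $b(p)=a_\pi(p)$ for all $p>P$ that do not divide $Q$. Then for $y\geq1$ we have
$$\sum_{n\leq y}b(n)\ll_P Q^2y^{1-1/200}.$$
\end{lemma}

\begin{proof}
The function $L(s,\pi)$ is a product of Hecke $L$-functions of non-trivial characters of finite order. Hence it is entire, and for $\Re s\geq3/4$ it obeys the convexity bound
$$L(s,\pi)\ll_\epsilon\left(Q(1+|\Im s|)^9\right)^{\max\{0,(1-\Re s)/2\}+\epsilon}.$$
We have $\sum_nb(n)n^{-s}=L(s,\pi)E(s)$, where the Euler product $E(s)$ converges absolutely and is $O_P(Q)$ for $\Re s\geq3/4$. Moreover $|b(n)|\leq n^{1/400}$. The lemma follows from Perron's formula, truncated at height $y^{1/100}$, on moving the contour to $\Re s=3/4$.
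\end{proof}

Each $\sigma\in\mathcal S(Q)$ equals $\rho$ or $\xi\oplus\rho$, where $\rho=\xi\otimes\std_L$ is irreducible and monomial, has a real character and has conductor $O(Q)$. We call $\rho$ the \textit{core} of $\sigma$; at most two $\sigma$ share a core. Given $P\geq9^{400}$, let $b_\rho$ be the completely multiplicative function with $b_\rho(p)=a_\rho(p)$ for $p>P$ and $b_\rho(p)=0$ otherwise. Put $B_\rho(u)=\sum_{n\leq u}b_\rho(n)$.

\begin{lemma}\label{lem:transfer}
Let $\sigma$ have core $\rho$, let $0<\alpha\leq1/200$ and let $\Theta\geq1$. Assume that $|B_\rho(u)|\leq\Theta u^{1-\alpha}$ for all $u\geq1$. Then the limit $r_\sigma(q):=\lim_{y\to\infty}M_\sigma(y;q)/y$ exists, it vanishes unless $\sigma=1\oplus\rho$, and for $y\geq 1$ we have
$$M_\sigma(y;q)=r_\sigma(q)y+O_{P,\alpha,\epsilon}\left(q^\epsilon\Theta y^{1-\alpha/2}\right).$$
\end{lemma}

\begin{proof}
Write the multiplicative function that is summed in $M_\sigma(y;q)$ as $\beta*b_\rho$ if $\sigma=\rho$, and as $\xi*\beta*b_\rho$ if $\sigma=\xi\oplus\rho$. The Euler factor of $\beta$ at $p$ is a polynomial in $p^{-s}$ of degree at most $3$ with bounded coefficients. It has no linear term unless $p\leq P$ or $p\mid q$. Hence $\sum_m|\beta(m)|m^{-3/4}\ll q^\epsilon$, and $\gamma:=\beta*b_\rho$ satisfies
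$$\sum_{n\leq u}\gamma(n)\ll q^\epsilon\Theta u^{1-\alpha}\quad\textrm{ and }\quad\sum_{n\leq u}|\gamma(n)|\ll q^\epsilon u^{1+1/400}.$$
This settles the case $\sigma=\rho$. In the other case we write
$$M_\sigma(y;q)=\sum_{n\leq\sqrt y}\gamma(n)\sum_{m\leq y/n}\xi(m)+\sum_{m\leq\sqrt y}\xi(m)\sum_{\sqrt y<n\leq y/m}\gamma(n).$$
The second double sum is $\ll q^\epsilon\Theta y^{1-\alpha/2}$. In the first, the inner sum is $O(1)$ if $\xi=\chi_4$ and is $y/n+O(1)$ if $\xi=1$. By partial summation the series $\sum_n\gamma(n)/n$ converges, and its tail beyond $\sqrt y$ is $\ll q^\epsilon\Theta y^{-\alpha/2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:analytic}}\label{s:short}
Take $P=9^{400}$. By Lemma~\ref{lem:long} we can apply Lemma~\ref{lem:transfer} with $\alpha=1/200$ and $\Theta\ll Q^2$, which gives the asymptotic in part (i). Comparing it at $y=(qQ)^{800}$ with the trivial bound
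\begin{equation}\label{eq:trivial}
|M_\sigma(y;q)|\leq\sum_{n\leq y}\tau_3(n)\ll y(\log2y)^2
\end{equation}
gives the bound for $r_\sigma(q)$.

We turn to part (ii). Let $C\geq40$ be an absolute constant that we specify below, and put $\alpha=\eta/(11C)$. Choose $P\geq\max\{9^{400},3^{2/\alpha}\}$, so that $|b_\rho(n)|\leq n^{\alpha/2}$. Implied constants may now depend on $\eta$.

Let $\mathcal R$ be the set of cores of the elements of $\mathcal S(X^4)$. It has $O(X^4)$ elements by the theorems of Dav\-en\-port--Heilbronn and Bhargava~\cite{B05}. If $\rho\neq\rho'$ lie in $\mathcal R$, then $\rho\otimes\rho'$ has no trivial constituent, because both are irreducible and self-dual. So Lemma~\ref{lem:long} applies to $b_\rho b_{\rho'}$ as well as to $b_\rho$, with $Q\ll X^{O(1)}$. We can therefore fix $C$ so that for all $Z\geq X^C$ and $\rho\in\mathcal R$ one has
\begin{equation}\label{eq:long}
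B_\rho(Z)\ll Z^{1-1/400}\quad\textrm{ and }\quad\sum_{\rho'\in\mathcal R\setminus\{\rho\}}\Big|\sum_{n\leq Z}b_\rho(n)b_{\rho'}(n)\Big|\ll Z.
\end{equation}
The Gram matrix of the vectors $(b_\rho(n))_{n\leq Z}$ thus has absolute row sums $O(Z^{1+\alpha})$. By duality, for all complex numbers $x_n$ we get
\begin{equation}\label{eq:largesieve}
\sum_{\rho\in\mathcal R}\Big|\sum_{n\leq Z}x_nb_\rho(n)\Big|^2\ll Z^{1+\alpha}\sum_{n\leq Z}|x_n|^2.
\end{equation}

Let $X^{\eta/4}\leq u\leq X^C$ and let $k$ be the least positive integer for which $Z:=u^k\geq X^C$. Then $k\ll1$ and $Z\leq X^{2C}$. By complete multiplicativity $B_\rho(u)^k=\sum_{n\leq Z}x_nb_\rho(n)$, where $0\leq x_n\leq\tau_k(n)$ does not depend on $\rho$. Hence~\eqref{eq:largesieve} gives $\sum_\rho|B_\rho(u)|^{2k}\ll Z^{2+2\alpha}$, and so
$$\#\{\rho\in\mathcal R:|B_\rho(u)|>u^{1-\alpha}\}\ll Z^{4\alpha}\leq X^{8C\alpha}.$$
We use this at each of the $O(X^{3C\alpha})$ points $X^{\eta/4}(1+X^{-2C\alpha})^j\leq X^C$ with $j\geq0$. This discards $O(X^{11C\alpha})=O(X^\eta)$ cores. Passing from any $u\in[X^{\eta/4},X^C]$ to the nearest such point below it changes $B_\rho(u)$ by at most $(u^{1-2\alpha}+1)u^{\alpha/2}$. Together with~\eqref{eq:long}, this shows that each remaining core has $B_\rho(u)\ll u^{1-\alpha}$ for all $u\geq X^{\eta/4}$. For smaller $u$ we have $|B_\rho(u)|\leq u^{1+\alpha/2}\leq X^{3\alpha\eta/8}u^{1-\alpha}$.

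Lemma~\ref{lem:transfer} now applies with $\Theta\ll X^{3\alpha\eta/8}$. For $y\geq X^\eta$ its error term is $\ll q^\epsilon yX^{-\alpha\eta/8}$, so that we can take $\delta=\alpha\eta/16$.\qed

\subsection{A mean value}\label{s:mean}
Let $\mathcal F$ be the set of cubic fields $F$ whose discriminant $d_F$ is odd and square-free. None of them is Galois. For $F\in\mathcal F$ and $\sigma=1\oplus\std_F$ we write $a_F=a_\sigma$ and $r_F=r_\sigma(2|d_F|)$. Let $C^+=1/12$ and $C^-=1/4$.

\begin{lemma}\label{lem:mean}
As $D\to\infty$ we have
$$\sum_{\substack{F\in\mathcal F\\0<\pm d_F\leq D}}r_F=\left(\frac{C^\pm\fS}{2}+o(1)\right)D.$$
\end{lemma}

\begin{proof}
We use two known estimates. Let $m$ be square-free and prescribe a splitting type at each $p\mid m$. By Taniguchi--Thorne~\cite[Theorem 1.3]{TT}, the number of cubic fields with these types and $0<\pm\Disc\leq D$ is
$$C^\pm D\prod_{p\nmid m}(1-p^{-3})\prod_{p\mid m}(1-p^{-1})\mu_p+O(m^2D^{5/6}).$$
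Here $\mu_p=1/6,1/2,1/3,1/p,1/p^2$ for the types $(111),(12),(3),(1^21),(1^3)$ respectively. Secondly, the number of cubic fields with $|\Disc|\leq D$ that are totally ramified at every $p\mid m$ is $O(Dm^{-3/2})$; see~\cite[\S 3]{BBP}.

A cubic field lies in $\mathcal F$ exactly when it is unramified at $2$ and nowhere totally ramified. We detect the last condition by M\"obius inversion, using the first estimate for moduli up to $D^{1/30}$ and the second for larger ones. On the three unramified types $a_F(p)$ takes the values $3,1,0$, and $3/6+1/2=1$. So for odd square-free $n$ we obtain
\begin{equation}\label{eq:cubic}
\sum_{\substack{F\in\mathcal F,\ 0<\pm d_F\leq D\\ \gcd(n,d_F)=1}}a_F(n)=\frac{C^\pm D}{2}\prod_{p>2}\left(1-\frac1{p^2}\right)\prod_{p\mid n}\frac{p}{p+1}+O\left(n^3D^{59/60}\right).
\end{equation}

Apply Theorem~\ref{thm:analytic}(ii) with $X=D$, $\eta=1/1000$ and $y=D^\eta$. For all but $O(D^\eta)$ fields it gives
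$$r_F=\frac1y\sum_{\substack{n\leq y\\ \gcd(n,2d_F)=1}}\mu(n)^2a_F(n)+O(D^{-\delta}),$$
and for the other fields both sides are $O((\log D)^2)$. We sum this over $F$ by means of~\eqref{eq:cubic}. The function that equals $\prod_{p\mid n}p/(p+1)$ on odd square-free $n$, and vanishes otherwise, has mean value $\frac12\prod_{p>2}(1-\frac1p)(1+\frac1{p+1})$. Our sum is therefore asymptotic to
\[\frac{C^\pm D}{4}\prod_{p>2}\left(1-\frac1p\right)^2\left(1+\frac2p\right)=\frac{C^\pm\fS}{2}D.\qedhere\]
\end{proof}

\section{Class field theory}\label{s:cft}

\subsection{Lifting projective representations}
All embeddings of $S_4$ in $\PGL_2(\CC)$ are conjugate and have trivial centraliser. So a quartic $S_4$-field $K$ is the same as a conjugacy class of projective representations $\bar\rho_K$ with image $S_4$, and distinct lifts of a fixed $\bar\rho_K$ to $\GL_2(\CC)$ are not isomorphic. We write $I_p\subset D_p\subset G_\Q$ for the inertia and decomposition groups at $p$.

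We recall a theorem of Tate~\cite[\S 6]{Serre}. Suppose that for each prime $p$ we are given a lift $\rho_p$ of $\bar\rho_K|_{D_p}$, and that almost all $\rho_p$ are unramified. Then $\bar\rho_K$ has exactly one lift that agrees with $\rho_p$ on $I_p$ for every $p$.

\begin{lemma}\label{lem:lift}
For square-free $N$ we have $s(N)=\sum_{K\in\mathcal K,\,N(K)=N}w(K)$.
\end{lemma}

\begin{proof}
Let $\rho$ be counted by $s(N)$ and let $p\mid N$. Then $\rho$ is tame at $p$ and $I_p$ fixes exactly a line, so $\rho|_{I_p}=1\oplus\det\rho$. Thus $\rho(I_p)$ is generated by a reflection, and $p$ is odd. A reflection is not scalar, hence the quartic field $K$ of $\rho$ lies in $\mathcal K$ and $N(K)=N$. The group $\rho(D_p)$ commutes with this reflection. It is therefore diagonal and has cyclic projective image.

Conversely, let $K\in\mathcal K$ have $N(K)=N$ and $w(K)\neq0$. For $p\mid N$ we can write $\bar\rho_K|_{D_p}=\mathrm{diag}(\psi,1)$ in a suitable basis, where $\psi|_{I_p}$ has order $2$. Exactly two lifts of $\bar\rho_K|_{I_p}$ have image generated by a reflection. They extend to $D_p$ as $\mathrm{diag}(\psi,1)$ and $\mathrm{diag}(1,\psi^{-1})$. For $p\nmid N$ there is an unramified lift. By Tate's theorem exactly $2^{\omega(N)}=w(K)$ global lifts have this behaviour on inertia. They have conductor $N$. The square of their determinant is everywhere unramified and hence trivial.
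\end{proof}

The next result is the reciprocity law behind the first step of our method.

\begin{lemma}\label{lem:reciprocity}
For every $K\in\mathcal K$ we have $\prod_{p\mid N(K)}\epsilon_p(K)=\kappa(K)\chi_4(N(K))$.
\end{lemma}

\begin{proof}
Let $N=N(K)$ and let $\psi$ be the quadratic character of conductor $N$, which takes the value $\chi_4(N)$ on complex conjugation. Through the projection and the determinant, the group $\Gamma$ of Remark~\ref{rem:constant} is a central extension of $S_4\times\{\pm1\}$ by $\{\pm1\}$. The obstruction to lifting $(\bar\rho_K,\psi)$ to $\Gamma$ lies in $\mathrm{Br}(\Q)[2]$, and we find the places where it vanishes.

It vanishes at $p\nmid N$, since the homomorphism is unramified there. At $p\mid N$, both elements of $\Gamma$ above a generator of inertia are reflections. By the presentation of the tame Galois group, a local lift exists if and only if they commute with the elements above Frobenius. As in the previous proof, this means that $\epsilon_p(K)=1$. The elements of order at most $2$ in $\Gamma$ are $\pm1$ and the reflections. Hence a lift exists at the real place if and only if $\kappa(K)=\chi_4(N)$. The lemma follows because the obstruction is non-trivial at an even number of places.
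\end{proof}

\subsection{Quartic fields with a given resolvent}
Let $F$ be a non-Galois cubic field and write $\mathrm N$ for the norm to $\Q$. Let $K$ be a quartic $S_4$-field with cubic resolvent $F$. The action of $S_4$ on the three partitions $12|34$, $13|24$, $14|23$ gives $F$, and its action on the six $2$-element subsets gives a quadratic extension $K_6/F$.

It is classical that $K\mapsto K_6$ is a bijection onto the quadratic extensions $F(\sqrt\gamma)$ with $\mathrm N\gamma\in\Q^{\times2}$; see~\cite{Baily} or~\cite[\S 2]{CT}. In terms of the id\`ele class character $\chi$ of $K_6/F$, the condition on $\mathrm N\gamma$ says that $\chi$ is trivial on $\Ad_\Q^\times$. One has
\begin{equation}\label{eq:induced}
\Ind_F^\Q\chi=\std_K\quad\textrm{ and }\quad|\Disc(K)|=|\Disc(F)|\,\mathrm N(\mathrm{cond}\,\chi).
\end{equation}

If $K\in\mathcal K$ then its resolvent $F$ lies in $\mathcal F$ and $d_F=d(K)$. For the rest of this section fix $F\in\mathcal F$ and write $d=d_F$. For $p\mid d$ let $\fq_p$ be the ramified prime of $F$ above $p$, and put $\fD=\prod_{p\mid d}\fq_p$. Let $\mathcal A_F$ be the set of ideals of $F$ whose norm is square-free and coprime to $2d$. Let
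$$U=F_\infty^\times\times\prod_{\fp}\mathcal O_\fp^\times\subset\Ad_F^\times.$$
For $\fa\in\mathcal A_F$ let $\theta_\fa$ be the character of $U$ given by the product of the quadratic residue symbols at the primes dividing $(\mathrm N\fa)\fa^{-1}$. The residue degrees of these primes above any $p\mid\mathrm N\fa$ add up to $2$, so $\theta_\fa$ is trivial on $\widehat\Z^\times$.

Let $\Omega_F$ be the group of homomorphisms $\varsigma:F_\infty^\times\to\{\pm1\}$ that are trivial on $\R^\times$. It has order $4$ if $d>0$ and order $1$ if $d<0$. Put $\kappa(\varsigma)=1$ if $d>0$ and $\varsigma=1$, and $\kappa(\varsigma)=-1$ otherwise.

\begin{lemma}\label{lem:dictionary}
The fields $K\in\mathcal K$ with resolvent $F$ correspond bijectively to the id\`ele class characters $\chi$ of $F$ of order $2$ such that $\chi|_U=\theta_\fa\varsigma$ for some $\fa\in\mathcal A_F$ and $\varsigma\in\Omega_F$. One has $f(K)=\mathrm N\fa$, $\kappa(K)=\kappa(\varsigma)$ and
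$$\epsilon_p(K)=\begin{cases}\chi(\fq_p),&p\mid d,\\ \left(\frac dp\right)\chi(\fp),&p=\mathrm N\fp\textrm{ with }\fp\mid\fa.\end{cases}$$
\end{lemma}

\begin{proof}
Let $K\in\mathcal K$, and let $I\subset D\subset S_4$ be its inertia and decomposition groups at a ramified prime $p$. The primes of $F$ above $p$ are the $D$-orbits of partitions. Such a prime ramifies in $K_6$ when some element of $I$ exchanges the two halves of a partition in the orbit. It splits when no element of $D$ does.

Suppose that $I=\langle(12)\rangle$. Then $\chi$ is unramified above $p$, the prime $\fq_p$ is the orbit of $13|24$, and $D$ is either $I$ or $\langle(12),(34)\rangle$. Only the second group exchanges the halves of $13|24$. Thus $\epsilon_p(K)=\chi(\fq_p)$.

Suppose that $I=\langle(12)(34)\rangle$. Then $12|34$ gives a prime $\fp$ of degree one at which $\chi$ is unramified, while $\chi$ is tamely ramified at the other primes above $p$. Modulo $I$, Frobenius is one of $1$, $(1324)$, $(12)$, $(13)(24)$, and $D$ is cyclic in the first two cases only. The corresponding values of $((\frac dp),\chi(\fp))$ are $(1,1)$, $(-1,-1)$, $(-1,1)$, $(1,-1)$. This proves the formula for $\epsilon_p(K)$ and shows that $\chi|_U$ has the stated form. The formula for $\kappa(K)$ holds since $K$ and $K_6$ have the same Galois closure.

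Conversely, if $\chi|_U=\theta_\fa\varsigma$ then $\chi$ is trivial on $\Ad_\Q^\times=\Q^\times\R_{>0}\widehat\Z^\times$. So it comes from a quartic field $K$, and $|\Disc(K)|=|d|(\mathrm N\fa)^2$ by~\eqref{eq:induced}. A prime $p\mid d$ divides this exactly once, so its inertia group is generated by a transposition. A prime $p\mid\mathrm N\fa$ is odd and unramified in $F$, so its inertia group is a cyclic subgroup of the normal Klein four-group. Hence $K\in\mathcal K$.
\end{proof}

\subsection{Summing over characters of a given conductor}
Let $n_\infty$ be the number of infinite places of $F$ and let $h_F=\#\Cl(F)[2]$. For a square-free ideal $\fb$ define
$$\Sigma(\fb):=\{\beta\in F^\times/F^{\times2}:(\beta)\fb\textrm{ is the square of a fractional ideal}\}.$$
This set is empty if the class of $\fb$ is not a square, and otherwise it is a coset of the group $\Sigma(1)$. By the unit theorem $\#\Sigma(1)=2^{n_\infty}h_F$. Fix an id\`ele $t_\fb$ with a uniformiser at each prime dividing $\fb$ and with $1$ at all other places. For $\beta\in\Sigma(\fb)$ there is a unique $u_\beta\in U/U^2$ such that $\beta t_\fb\in u_\beta\Ad_F^{\times2}$.

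\begin{lemma}\label{lem:duality}
For every continuous character $\theta:U\to\{\pm1\}$ we have
$$\sum_{\chi|_U=\theta}\chi(t_\fb)=2^{-n_\infty}\sum_{\beta\in\Sigma(\fb)}\theta(u_\beta),$$
where $\chi$ runs over the id\`ele class characters of $F$ with $\chi^2=1$.
\end{lemma}

\begin{proof}
There is an exact sequence of $\mathbb F_2$-vector spaces
$$\Sigma(1)\to U/U^2\to\Ad_F^\times/F^\times\Ad_F^{\times2}\to\Cl(F)/\Cl(F)^2\to1.$$
If $\theta$ is non-trivial on the image of $\Sigma(1)$, then both sides vanish. Otherwise there are exactly $h_F$ characters $\chi$, and they differ by the characters of $\Cl(F)/\Cl(F)^2$. If the class of $\fb$ is not a square, then both sides vanish again. If it is a square, then $\chi(t_\fb)=\theta(u_\beta)$ for every $\chi$ and every $\beta$, and the two sides agree.
\end{proof}

We now describe how the right side depends on the conductor. For $\beta\in F^\times/F^{\times 2}$ let $\psi_\beta$ be the character of $F(\sqrt{\beta\mathrm N\beta})/F$. Note that $\beta\mathrm N\beta$ has square norm.

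\begin{lemma}\label{lem:hecke}
Consider triples $(\fc,\fa_1,\beta)$ with $\fc\mid\fD$, $\fa_1\in\mathcal A_F$ and $\beta\in\Sigma(\fc\fa_1)$.\\
\textnormal{(i)} If $\fa_2\in\mathcal A_F$ has norm coprime to $\mathrm N\fa_1$, then $\theta_{\fa_2}(u_\beta)=\psi_\beta(\fa_2)$.\\
\textnormal{(ii)} The character $\psi_\beta$ determines $\fc$, $\fa_1$ and $\pm\beta$. It is trivial exactly when $\fc=\fa_1=(1)$ and $\beta=\pm1$.\\
\textnormal{(iii)} For $\xi\in\{1,\chi_4\}$ we have $\xi\otimes\Ind_F^\Q\psi_\beta\in\mathcal S(Q)$ with $Q\ll(|d|\mathrm N\fa_1)^3$.
\end{lemma}

\begin{proof}
Let $\fp\mid\fa_2$ have norm $p$. We can represent $\beta$ by an element that is a unit at all primes above $p$. Then
$$\prod_{\fp'\mid p,\ \fp'\neq\fp}\left(\frac{\beta}{\fp'}\right)=\left(\frac{\mathrm N\beta}{p}\right)\left(\frac\beta\fp\right)=\left(\frac{\beta\mathrm N\beta}{\fp}\right),$$
which proves (i).

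Suppose that $(\fc',\fa_1',\beta')$ is a second triple with $\psi_{\beta'}=\psi_\beta$. Then $\beta'=r\beta$ for a square-free integer $r$, and $(r)\fc\fc'\fa_1\fa_1'$ is a square. A prime $p\mid r$ cannot divide $d$, since the unramified prime above it does not divide $\fc\fc'\fa_1\fa_1'$. Nor can it be coprime to $d$. Indeed, all primes above $p$ would then divide $\fa_1\fa_1'$, although their residue degrees add up to $3$. Thus $r=\pm1$, and (ii) follows.

If $\psi_\beta=1$ then $\Ind_F^\Q\psi_\beta=1\oplus\std_F$. Otherwise, by~\eqref{eq:induced}, it is $\std_L$ for a quartic field $L$ with resolvent $F$. This field is unramified outside $2d\,\mathrm N\fa_1$. Its inertia groups are $2$-groups, so each odd prime divides $\Disc(L)$ at most three times. The power of $2$ in the discriminant of a quartic field is bounded, and (iii) follows.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:fields}}\label{s:proofs}

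\subsection{Proof of Theorem~\ref{thm:fields}}
Fix $\nu$ and fix $0<\eta<\min\{\eta_0,1/2000\}$. For $F\in\mathcal F$ with $|d_F|\leq X^{1-\eta}$, let $T_F$ be the sum of $w(K)$ over the fields $K\in\mathcal K$ that have resolvent $F$ and satisfy $\kappa(K)=\nu$ and $1<f(K)\leq X/|d_F|$. Every other field in the theorem has $f(K)\leq X^\eta$. By Theorem~\ref{thm:sieve} we therefore have
\begin{equation}\label{eq:split}
\sum_{\substack{K\in\mathcal K,\ N(K)\leq X\\ \kappa(K)=\nu}}w(K)=\sum_{\substack{F\in\mathcal F\\ |d_F|\leq X^{1-\eta}}}T_F+O(X+\eta X\log X),
\end{equation}
with an absolute implied constant. In the three steps below, implied constants may depend on $\eta$. We write $d=d_F$ and $Y=X/|d|$.

\subsubsection*{First step: reflect}
Let $K$ correspond to $\chi$ and $\fa\neq(1)$ under Lemma~\ref{lem:dictionary}. Expanding the product that defines $w(K)$ gives
$$w(K)=\sum_{\fc\mid\fD}\ \sum_{\fa_1\fa_2=\fa}\left(\frac{d}{f_1}\right)\chi(\fc\fa_1),\qquad\textrm{ where } f_i:=\mathrm N\fa_i.$$
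We have $f_1\neq f_2$, because $f_1f_2$ is square-free and exceeds $1$. By Lemma~\ref{lem:reciprocity}, replacing $(\fc,\fa_1,\fa_2)$ by $(\fD\fc^{-1},\fa_2,\fa_1)$ multiplies the summand by $\nu\chi_4(|d|\mathrm N\fa)$. Hence
\begin{equation}\label{eq:reflect}
w(K)=\sum_{\fc\mid\fD}\ \sum_{\substack{\fa_1\fa_2=\fa\\ f_1<f_2}}\big(1+\nu\chi_4(|d|f_1)\chi_4(f_2)\big)\left(\frac{d}{f_1}\right)\chi(\fc\fa_1).
\end{equation}

\subsubsection*{Second step: dualise}
Fix $\fc,\fa_1,\fa_2$ and $\varsigma$, and sum the term in~\eqref{eq:reflect} over all $\chi$ with $\chi|_U=\theta_{\fa_1}\theta_{\fa_2}\varsigma$. These characters are non-trivial, since $\fa_2\neq(1)$. They are unramified at the primes dividing $\fb=\fc\fa_1$, so that $\chi(\fb)=\chi(t_\fb)$. Lemmas~\ref{lem:duality} and~\ref{lem:hecke}(i) give
$$\sum_\chi\chi(\fc\fa_1)=2^{-n_\infty}\sum_{\beta\in\Sigma(\fc\fa_1)}(\theta_{\fa_1}\varsigma)(u_\beta)\,\psi_\beta(\fa_2).$$
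Only the last factor depends on $\fa_2$. For $\xi\in\{1,\chi_4\}$ put
$$\sigma=\xi\otimes\Ind_F^\Q\psi_\beta\quad\textrm{ and }\quad q=2|d|f_1.$$
If $n$ is square-free and coprime to $q$, then the sum of $\xi(n)\psi_\beta(\fa_2)$ over the ideals $\fa_2$ of norm $n$ is $a_\sigma(n)$. Summing over $\fa_2$ we arrive at
\begin{equation}\label{eq:dual}
T_F=2^{-n_\infty}\sum_{\substack{\varsigma\in\Omega_F\\ \kappa(\varsigma)=\nu}}\ \sum_{\fc\mid\fD}\ \sum_{\substack{\fa_1\in\mathcal A_F\\ f_1<\sqrt Y}}\ \sum_{\beta\in\Sigma(\fc\fa_1)}\ \sum_{\xi\in\{1,\chi_4\}}\pm\big(M_\sigma(Y/f_1;q)-M_\sigma(f_1;q)\big),
\end{equation}
where the signs depend on the variables of summation.

By Lemma~\ref{lem:hecke}, the representation $\sigma$ contains the trivial one only for $\fc=\fa_1=(1)$, $\beta=\pm1$ and $\xi=1$. In these terms $r_\sigma(q)=r_F$, and the sign is positive because $\varsigma(-1)=1$. The main term of~\eqref{eq:dual} is thus $\lambda_Fr_FY$, where
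$$\lambda_F:=2^{1-n_\infty}\#\{\varsigma\in\Omega_F:\kappa(\varsigma)=\nu\}.$$
If $\nu=-1$ then $\lambda_F=3/4$ for $d>0$ and $\lambda_F=1/2$ for $d<0$. If $\nu=1$ then $\lambda_F=1/4$ for $d>0$ and $\lambda_F=0$ for $d<0$.

\subsubsection*{Third step: average}
Let $\mathcal T$ be the set of tuples $t=(F,\fc,\fa_1,\beta,\xi)$ that occur in~\eqref{eq:dual} as $F$ ranges over the fields with $|d|\leq X^{1-\eta}$. For $t\in\mathcal T$ put
$$y_t=\frac{X}{|d|f_1}\quad\textrm{ and }\quad E_t=|M_\sigma(y_t;q)-r_\sigma(q)y_t|+|M_\sigma(f_1;q)|.$$
Note that $y_t\geq\sqrt Y\geq\max\{f_1,X^{\eta/2}\}$. We claim that
\begin{equation}\label{eq:error}
\sum_{t\in\mathcal T}E_t\ll X.
\end{equation}
For large $X$, Lemma~\ref{lem:hecke}(iii) shows that every $\sigma$ lies in $\mathcal S(X^4)$. We use Theorem~\ref{thm:analytic}(ii) with $\eta/4$ in place of $\eta$, and we may assume that $\delta\leq\eta/5$. Call $t$ \textit{exceptional} if its $\sigma$ is among the exceptions.

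If $t$ is not exceptional then $E_t\ll y_tX^{-\delta}$. For the first term of $E_t$ this is the statement of the theorem. For the second it follows from the theorem when $f_1\geq X^{\eta/4}$, since then $r_\sigma(q)=0$, and from~\eqref{eq:trivial} otherwise. Bhargava~\cite[Theorem 5]{B05} proved that the sum of $h_F$ over cubic fields with $|d_F|\leq D$ is $O(D)$. Hence these tuples contribute
$$\ll X^{1-\delta}\sum_{\substack{F\in\mathcal F\\ |d_F|\leq X}}\frac{2^{\omega(d_F)}h_F}{|d_F|}\sum_{f_1\leq X}\frac{\tau_3(f_1)}{f_1}\ll X^{1-\delta/2}.$$

Given $\xi$, the representation $\sigma$ determines its cubic or quartic field, and therefore it determines $F$ and $\psi_\beta$. By Lemma~\ref{lem:hecke}(ii) there are thus only $O(X^{\eta/4})$ exceptional tuples. Those with $|d|f_1\geq X^{\eta/2}$ have $E_t\ll X^{1-\eta/2}(\log X)^2$, by~\eqref{eq:trivial} and the bound for $r_\sigma(q)$. For those with $|d|f_1<X^{\eta/2}$ we use Theorem~\ref{thm:analytic}(i) with $q\ll X^{\eta/2}$ and $Q\ll X^{3\eta/2}$. It gives $E_t\ll X^{1-1/400+7\eta/2}$. Since $\eta<1/2000$, both kinds contribute $O(X)$ in total. This proves~\eqref{eq:error}.

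By~\eqref{eq:dual} and~\eqref{eq:error}, followed by Lemma~\ref{lem:mean} and partial summation, we obtain
$$\sum_{\substack{F\in\mathcal F\\ |d_F|\leq X^{1-\eta}}}T_F=X\sum_{\substack{F\in\mathcal F\\ |d_F|\leq X^{1-\eta}}}\frac{\lambda_Fr_F}{|d_F|}+O(X)=\big((1-\eta)c_\nu\fS+o(1)\big)X\log X.$$
Here we used that
$$\frac12\left(\frac34C^++\frac12C^-\right)=\frac3{32}=c_{-1}\quad\textrm{ and }\quad\frac12\cdot\frac14C^+=\frac1{96}=c_1.$$
We insert this into~\eqref{eq:split} and divide by $X\log X$. Letting $X\to\infty$ and then $\eta\to0$ proves the theorem.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
If $w(K)\neq0$ then $\kappa(K)=\chi_4(N(K))$ by Lemma~\ref{lem:reciprocity}. Together with Lemma~\ref{lem:lift}, this shows that the sums in Theorems~\ref{thm:main} and~\ref{thm:fields} are equal.\qed

\subsection{Proof of Corollary~\ref{cor:forms}}
By Deligne--Serre~\cite{DS} and Langlands--Tunnell~\cite{Tunnell}, the normalised octahedral newforms of weight one, level $N$ and character $\psi$ are in bijection with the isomorphism classes of odd representations that have projective image $S_4$, conductor $N$ and determinant $\psi$. A lift of $\bar\rho_K$ is odd exactly when complex conjugation is not scalar, that is, when $\kappa(K)=-1$. For the representations counted by $s(N)$ we have just seen that this means $N\equiv-1\md4$. The corollary is therefore the case $\nu=-1$ of Theorem~\ref{thm:main}.\qed

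\begin{thebibliography}{99}

\bibitem{ASVW} S. A. Altu\u{g}, A. Shankar, I. Varma and K. H. Wilson, The number of $D_4$-fields ordered by conductor. \textit{J. Eur. Math. Soc.} \textbf{23} (2021), 2733--2785.

\bibitem{Baily} A. M. Baily, On the density of discriminants of quartic fields. \textit{J. reine angew. Math.} \textbf{315} (1980), 190--210.

\bibitem{BBP} K. Belabas, M. Bhargava and C. Pomerance, Error estimates for the Davenport--Heilbronn theorems. \textit{Duke Math. J.} \textbf{153} (2010), 173--210.

\bibitem{B04} M. Bhargava, Higher composition laws III: The parametrization of quartic rings. \textit{Ann. of Math.} \textbf{159} (2004), 1329--1360.

\bibitem{B05} M. Bhargava, The density of discriminants of quartic rings and fields. \textit{Ann. of Math.} \textbf{162} (2005), 1031--1063.

\bibitem{B07} M. Bhargava, Mass formulae for extensions of local fields, and conjectures on the density of number field discriminants. \textit{Int. Math. Res. Not.} (2007), Art. ID rnm052.

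\bibitem{BG} M. Bhargava and E. Ghate, On the average number of octahedral newforms of prime level. \textit{Math. Ann.} \textbf{344} (2009), 749--768.

\bibitem{CT} H. Cohen and F. Thorne, Dirichlet series associated to quartic fields with given cubic resolvent. \textit{Res. Number Theory} \textbf{2} (2016), Art. 29.

\bibitem{DS} P. Deligne and J.-P. Serre, Formes modulaires de poids 1. \textit{Ann. Sci. \'Ecole Norm. Sup.} \textbf{7} (1974), 507--530.

\bibitem{Duke} W. Duke, The dimension of the space of cusp forms of weight one. \textit{Int. Math. Res. Not.} (1995), 99--109.

\bibitem{DK} W. Duke and E. Kowalski, A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations. \textit{Invent. Math.} \textbf{139} (2000), 1--39.

\bibitem{Ell} J. S. Ellenberg, On the average number of octahedral modular forms. \textit{Math. Res. Lett.} \textbf{10} (2003), 269--273.

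\bibitem{FI} J. Friedlander and H. Iwaniec, Ternary quadratic forms with rational zeros. \textit{J. Th\'eor. Nombres Bordeaux} \textbf{22} (2010), 97--113.

\bibitem{Kl} J. Kl\"uners, The number of $S_4$-fields with given discriminant. \textit{Acta Arith.} \textbf{122} (2006), 185--194.

\bibitem{Malle} G. Malle, On the distribution of Galois groups, II. \textit{Experiment. Math.} \textbf{13} (2004), 129--135.

\bibitem{MV} P. Michel and A. Venkatesh, On the dimension of the space of cusp forms associated to 2-dimensional complex Galois representations. \textit{Int. Math. Res. Not.} (2002), 2021--2027.

\bibitem{Serre} J.-P. Serre, Modular forms of weight one and Galois representations. \textit{Algebraic number fields (Durham, 1975)}, 193--268, Academic Press, London, 1977.

\bibitem{ST} A. Shankar and F. Thorne, On the asymptotics of cubic fields ordered by general invariants. \textit{Comment. Math. Helv.} \textbf{99} (2024).

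\bibitem{Shiu} P. Shiu, A Brun--Titchmarsh theorem for multiplicative functions. \textit{J. reine angew. Math.} \textbf{313} (1980), 161--170.

\bibitem{TT} T. Taniguchi and F. Thorne, Secondary terms in counting functions for cubic fields. \textit{Duke Math. J.} \textbf{162} (2013), 2451--2508.

\bibitem{Tunnell} J. Tunnell, Artin's conjecture for representations of octahedral type. \textit{Bull. Amer. Math. Soc.} \textbf{5} (1981), 173--175.

\bibitem{Wolke} D. Wolke, Multiplikative Funktionen auf schnell wachsenden Folgen. \textit{J. reine angew. Math.} \textbf{251} (1971), 54--67.

\end{thebibliography}

\end{document}
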